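\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ra}{\rightarrow}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bG}{\mathbb G}
\newcommand{\bT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
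\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\an}{\mathrm{an}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Sen weights and the closure of the infinite fern}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the rigid generic fibre of a $p$-adic Hecke algebra. We determine which $p$-adic eigensystems lie in the Zariski closure in $X$ of the classical points of a fixed type, when the weights move away from the walls. For $\GL_2$ over $\Q$, under a mild residual hypothesis, we deduce that the infinite fern is dense in the whole Sen-null hypersurface, and that this hypersurface has finitely many irreducible components.
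\end{abstract}

\tableofcontents

\section{Introduction and notation}

Let $p\geq 5$ be a prime and $N$ be a positive integer prime to $p$. Let $\rhobar$ be an absolutely irreducible two-dimensional mod $p$ representation of $\Gal_{\Q}$, modular of tame level $\Gamma_1(N)$. Let $\bT$ be the component at $\rhobar$ of the Hecke algebra of the completed cohomology of this tame level, and let $X:=(\Spf \bT)^{\rig}$. The space $X$ carries a family $\rho$ of Galois representations.

By the work of Gouv\^ea and Mazur \cite{GM98}, \cite{Maz97}, extended in \cite{Boc01}, the eigenforms of level $N$ are in many cases Zariski dense in the spectrum of the deformation ring of $\rhobar$. This is a statement about bounded functions, and it fails on $X$: the constant term of the Sen polynomial of $\rho$ is an analytic function which vanishes at every eigenform. Its zero locus $X_0\subset X$ is the \textit{Sen-null hypersurface}, in which the infinite fern of \textit{loc.\ cit.} is drawn. The problem is then to find the Zariski closure of the fern in $X_0$. When $X$ is a three-dimensional ball, the fern argument produces irreducible components of $X_0$ inside this closure. The argument takes place near the modular points, so it says nothing about the other components, nor about their number. Note that $X_0$ also contains the twists of the fern by all characters of $p$-power order, and all the eigenforms that are supercuspidal at $p$. We prove:

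\begin{theorem}\label{thmA}
Assume that the semisimplification of $\rhobar|_{\Gal_{\Q_p}}$ is not a twist of $1\oplus 1$ or of $1 \oplus \overline{\varepsilon}$, where $\varepsilon$ is the cyclotomic character. Let $k_0$ be such that $\det \rhobar=\overline{\varepsilon}^{k_0-1}$ on the inertia group $I_p$.

(1) Let $\Sigma$ be any infinite set of integers $k\geq 2$ with $k\equiv k_0 \pmod{p-1}$. The eigenforms of level $N$ with weight in $\Sigma$ are Zariski dense in $X_0$.

(2) The hypersurface $X_0$ has finitely many irreducible components. Geometrically, it has at most twice as many as $X$.

(3) The locus in $X$ where the Sen polynomial and $\det \rho|_{I_p}$ take any prescribed values has finitely many irreducible components.
\end{theorem}

\begin{corollary}\label{corA}
Under the same hypothesis, each irreducible component of $X_0$ contains an eigenform of level $N$ and weight $k$ for every sufficiently large $k\equiv k_0 \pmod{p-1}$.
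\end{corollary}

The theorem is a special case of a result for $\GL_n$, in which $p$ is arbitrary. Let now $\Pi$ be a non-Eisenstein component of the space of $p$-adic automorphic forms on a definite unitary group split above $p$. Let $X$ be the generic fibre of its Hecke algebra, and $K=\prod_{v|p}\GL_n(\cO_v)$. Write $X^{\aut}$ for the set of $x\in X$ whose eigenspace $\Pi[x]$ is non-zero. The Sen polynomial and the determinant define a map $\zeta$ from $X$ to the space $\cB$ of pairs (infinitesimal character, central character) for $K$.

By a \textit{type} we mean a non-zero finite dimensional smooth representation $\sigma$ of $K$ with a central character. For a dominant weight $\lambda$, let $V_{\lambda}$ be the algebraic representation of highest weight $\lambda$, and $b(\lambda,\sigma)\in \cB$ be the parameter of $\sigma\otimes V_{\lambda}$. For a set $\Sigma$ of dominant weights, let
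\begin{equation*}
X(\Sigma,\sigma):=\{x\in X\ |\ \Hom_K(\sigma \otimes V_{\lambda}, \Pi[x])\neq 0 \text{ for some } \lambda\in \Sigma\}.
\end{equation*}
We call $\Sigma$ \textit{deep} if the Zariski closure of $b(\Sigma,\sigma)$ does not change when one removes the weights within any given distance of the walls.

\begin{theorem}\label{thmB}
Let $\sigma$ be a type, $\Sigma$ be deep, and $\cZ\subset \cB$ be the Zariski closure of $b(\Sigma,\sigma)$. A point $x\in X^{\aut}$ lies in the Zariski closure of $X(\Sigma,\sigma)$ if and only if $\zeta(x)\in \cZ$. This closure has finitely many irreducible components.
\end{theorem}

\begin{remark}
(1) The closure thus depends on $\sigma$ only through its central character. For example, for $\Sigma$ the set of all dominant weights, the classical points of any one type, supercuspidal or not, have the same closure as $X^{\aut}$. The theorem also applies to the multiples of a single regular weight (parallel weights).

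(2) The fern was extended to unitary groups by Chenevier \cite{Che11} and by Hellmann, Margerin and Schraen \cite{HMS22}. These works concern finite slope points, and let the weight vary in all directions. We use neither refinements nor eigenvarieties.

(3) On $\Spec \bT$, density results for other types are obtained by approximating continuous functions on $K$ by locally algebraic ones, see Emerton \cite[\S~5.4]{Em11} and Emerton--Pa\v{s}k\=unas \cite{EP20}. We follow the same strategy with locally analytic functions. There the closure of the matrix coefficients is in general a proper subspace, and the point is to identify it.

(4) Zariski density is not to be confused with $p$-adic approximation. Coleman and Stein \cite{CS04} gave eigenforms of infinite slope which are not limits of eigenforms of finite slope.
\end{remark}

Both theorems come from the following statement on the space $\cC$ of locally analytic functions on $K$ (Theorem \ref{main}): the closed span of the matrix coefficients of the $\sigma \otimes V_{\lambda}$, $\lambda\in \Sigma$, contains the full eigenspace $\cC[b]$ for every $b\in \cZ$. Here is an outline of its proof.

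In the coordinates of the big cell of the flag variety, $V_{\lambda}$ contains all polynomials of degree at most the distance from $\lambda$ to the walls. By analytic continuation in the weight, the closed span therefore contains the functions obtained from polynomials of \textit{arbitrary} degree. We evaluate these polynomials along the $K$-orbit of a flag that is defined over a larger field and has central stabilizer. By Runge's theorem we can then multiply by any locally constant function on $K$ modulo its centre. This removes the dependence on $\sigma$ and reduces us to a small neighbourhood of a point of $K$. There we conclude by the affinoid form of Duflo's theorem, due to Ardakov and Wadsley \cite{AW14}, which we reprove in the case we need.

\subsection*{Notation}
From now on $p$ is any prime, except in \S~\ref{secmod}. Let $G$ be a product of finitely many copies of $\GL_n$ over $\Z$, with $n\geq 2$. Let $B=TN^+$ be the upper triangular subgroup, $N^-$ be the lower unipotent subgroup, and $\Omega:=N^-TN^+$. We write $y\in \Omega$ as $y=\nu(y)t(y)n$ with $\nu(y)\in N^-$, $t(y)\in T$, $n\in N^+$. The matrix entries identify $N^-$ with an affine space $\bA^d$.

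\noindent Let $F$ be a finite extension of $\Q_p$, and $K\subset G(\cO_F)$ be a closed subgroup such that $\Lie(K)\otimes_{\Q_p} F \xrightarrow{\sim} \Lie(G_F)$. The group $\prod_{v|p}\GL_n(\cO_v)$ has this form, with one factor of $G$ for each embedding of each $\cO_v$ into $\cO_F$. Let $Z$ be the intersection of $K$ with the centre of $G$.

\noindent Let $E$ be a finite extension of $F$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Points of rigid spaces are classical points. We enlarge $E$ whenever needed, so that the point or character under consideration is defined over $E$. We write $\fg_{\cO}$, $\fg$, $\fg_{\F}$ for the Lie algebra of $G$ over $\cO$, $E$, $\F$, and similarly $\ft$, $\fn^{\pm}$ for $T$, $N^{\pm}$. Let $Z(\fg)$ be the centre of $U(\fg)$. For $\lambda\in \ft^*$, let $\chi_{\lambda}$ be the character of $Z(\fg)$ on a module of highest weight $\lambda$.

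\noindent Let $\widehat{Z}$ be the rigid space of continuous characters of $Z$, and
\begin{equation*}
\cB:=\{(\chi,\omega)\in (\Spec Z(\fg))^{\rig}\times \widehat{Z}\ |\ d\omega=\chi|_{\Lie Z}\}.
\end{equation*}
Let $\cC$ be the space of locally analytic functions $K\ra E$, with $K$ and $U(\fg)$ acting by right translation, and $\cC^*$ be its continuous dual. For $b=(\chi,\omega)\in \cB$ and a locally analytic representation $V$ of $K$, we denote by $V[b]$ the subspace on which $Z(\fg)$ acts via $\chi$ and $Z$ via $\omega$. The central character of a type $\sigma$ is $\omega_{\sigma}$.

\section{Matrix coefficients of locally algebraic representations}
We study the closure in $\cC$ of a set of matrix coefficients. By the Hahn--Banach theorem, this amounts to studying the distributions that annihilate them.

\subsection{Generalities}\label{secgen}
For $m\geq 2$, let $\bG_m$ be the affinoid subgroup of $G^{\rig}$ defined by $g\equiv 1 \pmod{p^m}$, and $K_m:=K\cap \bG_m$. The affinoid group $K\bG_m$ is a finite union of polydiscs. Let $\cC_m$ be the Banach space of rigid analytic functions on it. By the hypothesis on $\Lie(K)$, restriction to $K$ is injective on $\cC_m$, and $\cC=\varinjlim_m \cC_m$. We recall Runge's theorem in the form we need.

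\begin{lemma}\label{runge}
Let $\bD_m\subset \bA^1$ be the union of the closed discs of radius $|p^m|$ centred at the points of $\cO$. For any $r\geq 1$, the polynomials are dense in $\cO(\bD_m^r)$. In particular, the regular functions on $G$ are dense in $\cC$.
\end{lemma}
\begin{proof}
Let $P(y)=\prod_a (y-a)$, with $a$ running through representatives of $\cO/p^m$. The supremum of $|P|$ is the same number $\epsilon$ on each of the discs, and $|P|>\epsilon$ outside them. So $\bD_m$, and hence $\bD_m^r$, is a Weierstrass domain in the unit polydisc, which gives the first statement. The second follows since, in matrix coordinates, $K\bG_m$ is a union of connected components of $\bD_m^{\dim G}$.
\end{proof}

Let $U_m:=U(p^m\fg_{\cO})\subset U(\fg)$, and let $\widehat{U}_m$ be the Banach algebra obtained by completing $U_m$ and inverting $p$. We have $U_m/\varpi\cong \Sym \fg_{\F}$, which we view as the ring of functions on $\fg_{\F}$ by the trace form. Fix an ordered basis $(Y_i)$ of $\fg_{\cO}$, and put $Y_m^{\alpha}:=\prod_i (p^mY_i)^{\alpha_i}$ for a multi-index $\alpha$.

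Let $z_1,\dots,z_l\in U(\fg_{\cO})$ be the Capelli elements of the factors of $G$, of degrees $d_1,\dots,d_l$. They freely generate $Z(\fg)$, and their symbols are the coefficients of the characteristic polynomials. The elements $p^{md_i}z_i$ lie in $U_m$ and reduce to these symbols modulo $\varpi$. Put $\widehat{Z}_m:=E\langle p^{md_1}z_1,\dots,p^{md_l}z_l\rangle$.

Recall that, in any characteristic, the coefficients of the characteristic polynomial form a regular sequence, and cut out a reduced and irreducible scheme, the nilpotent cone $\cN$ (see \cite[\S\S~6--7]{Jan04}). Choose a set $A$ of multi-indices such that the monomials $Y^{\alpha}$, $\alpha\in A$, form a basis of $\F[\cN]$. They are then a basis of $\Sym \fg_{\F}$ over the polynomial ring generated by the symbols.

\begin{lemma}\label{kostant}
Each $v\in \widehat{U}_m$ is uniquely of the form $\sum_{\alpha\in A} c_{\alpha}(v) Y_m^{\alpha}$ with $c_{\alpha}(v)\in \widehat{Z}_m$ tending to $0$. The maps $c_{\alpha}$ are continuous and $\widehat{Z}_m$-linear. Let $\chi$ be a character of $Z(\fg)$ which extends to $\widehat{Z}_m$, and $I_m(\chi)\subset \widehat{U}_m$ be the closed ideal generated by $\ker \chi$. Then $v\in I_m(\chi)$ if and only if $\chi(c_{\alpha}(v))=0$ for all $\alpha\in A$.
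\end{lemma}
\begin{proof}
The products of the $Y_m^{\alpha}$, $\alpha\in A$, with the monomials in the $p^{md_i}z_i$ reduce to a basis of $U_m/\varpi$. So they form an orthonormal basis of $\widehat{U}_m$, and all the assertions follow.
\end{proof}

Next we express a distribution locally by elements of $\widehat{U}_m$. Put $K':=K_{m+2}$. For $h\in K'$, the matrix $\log h\in p^{m+2}\fg_{\cO}$ has norm at most $|p^2|$ in $\widehat{U}_m$. So we can form
\begin{equation*}
e(h):=\sum_{j\geq 0} \frac{(\log h)^j}{j!}\in \widehat{U}_m.
\end{equation*}
By the Campbell--Hausdorff formula, $e$ is an analytic homomorphism $K'\ra \widehat{U}_m^{\times}$, and its derivative is the natural inclusion. The ring $U_m$ acts on $\cC_m$ by operators of norm at most $1$. Hence for $f\in \cC_m$ and $g\in K$, the functional $D\mapsto (Df)(g)$ extends continuously to $\widehat{U}_m$. We denote it by $\langle D,f\rangle_g$. Taylor's formula reads $f(gh)=\langle e(h),f\rangle_g$ for $h\in K'$.

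Let $u\in \cC^*$. For $g\in K$, let $u_{m,g}\in \widehat{U}_m$ be the value of $u$ on the locally analytic function $K\ra \widehat{U}_m$ which sends $gh$ to $e(h)$ for $h\in K'$ and vanishes outside $gK'$. Fix a set $S_m$ of representatives of $Z/(Z\cap K')$. For $\omega\in \widehat{Z}$, put
\begin{equation*}
v_{m,g}(\omega):=\sum_{z\in S_m} \omega(z)\, u_{m,gz}\in \widehat{U}_m.
\end{equation*}
If $f\in \cC_m$ has central character $\omega$, then $\langle D,f\rangle_{gz}=\omega(z)\langle D,f\rangle_g$, and therefore
\begin{equation}\label{local}
u(1_{gK'Z}\, f)=\langle v_{m,g}(\omega),f\rangle_g.
\end{equation}

\begin{proposition}\label{closed}
Let $u\in \cC^*$.

(1) Let $b=(\chi,\omega)\in \cB$. If $v_{m,g}(\omega)\in I_m(\chi)$ for all sufficiently large $m$ and all $g\in K$, then $u$ annihilates $\cC[b]$.

(2) The set $\cB_u$ of $b\in \cB$ such that $u$ annihilates $\cC[b]$ is Zariski closed in $\cB$.
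\end{proposition}
\begin{proof}
(1) Let $f\in \cC[b]$. Then $f\in \cC_m$ for $m$ large, and $\langle -,f\rangle_g$ vanishes on $I_m(\chi)$. Summing (\ref{local}) over $g\in K/K'Z$, we get $u(f)=0$.

(2) Let $\cU\subset \cB$ be an affinoid open. Choose $m_0$ such that for all $m\geq m_0$ and $(\chi,\omega)\in \cU$, the character $\chi$ extends to $\widehat{Z}_m$, and $\omega(z)=\exp(d\omega(\log z))=\chi(e(z))$ for $z\in Z\cap K_{m+2}$. For $m\geq m_0$, $g\in K$ and $\alpha\in A$, consider the analytic function on $\cU$
\begin{equation*}
\gamma_{m,g,\alpha}(\chi,\omega):=\chi\big(c_{\alpha}(v_{m,g}(\omega))\big)=\sum_{z\in S_m}\omega(z)\chi(c_{\alpha}(u_{m,gz})).
\end{equation*}
We claim that $\cB_u\cap \cU$ is the common zero locus of these functions. By (1) and Lemma \ref{kostant}, it contains this locus. Conversely, let $b=(\chi,\omega)\in \cB_u\cap \cU$, and fix $m$, $g$, $\alpha$. Define a function $f$ supported on $gK'Z$ by
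\begin{equation*}
f(ghz):=\omega(z)\chi(c_{\alpha}(e(h))), \qquad h\in K',\ z\in Z.
\end{equation*}
It is well defined by the choice of $m_0$ and the $\widehat{Z}_m$-linearity of $c_{\alpha}$. It is locally analytic, and $(Df)(ghz)=\omega(z)\chi(c_{\alpha}(e(h)D))$ for $D\in U(\fg)$. So $f\in \cC[b]$, and $\gamma_{m,g,\alpha}(b)=u(f)=0$. The claim follows, and with it (2).
\end{proof}

\subsection{Principal series at a generic flag}

\begin{lemma}\label{flag}
There exist a finite extension $L$ of $F$ and a non-empty open subset $\Xi\subset G(\cO_L)$ such that for all $\xi\in \Xi$:

(1) $K\xi\subset \Omega(\cO_L)$;

(2) the map $K/Z\ra N^-(\cO_L)$, $h\mapsto \nu(h\xi)$, is injective.
\end{lemma}
\begin{proof}
Let $k_F$ be the residue field of $F$. Take $L/F$ unramified of degree at least $3$, and so large that the non-empty Zariski open set $\bigcap_{g\in G(k_F)} g^{-1}\Omega$ has a point $\overline{\xi}$ over the residue field of $L$. Any lift of $\overline{\xi}$ satisfies (1).

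The stabilizer of two opposite flags is a maximal torus. This torus acts freely, modulo the centre, on the flags whose first line has no zero coordinate (in each factor of $G$). So there is a Zariski dense open $O\subset G^3$ such that for $(\xi_0,\xi_1,\xi_2)\in O$, only central elements fix the three flags $\xi_iB$.

Let $\varphi$ be a generator of $\Gal(L/F)$. Since $L\otimes_F L\cong L^{[L:F]}$, the map $\xi\mapsto (\xi,\varphi\xi,\varphi^2\xi)$ sends any non-empty open subset of $G(L)$ to a Zariski dense subset of $G^3$. Let $\Xi$ be the set of lifts of $\overline{\xi}$ that are sent into $O$. It is open and non-empty. If $h\in K\subset G(F)$ fixes $\xi B$, then it fixes $(\varphi^i\xi)B$ for all $i$, hence $h\in Z$. This proves (2).
\end{proof}

We fix $L$ and $\Xi$, and assume $E\supset L$. Let $\kappa: T(\cO_L)\ra E^{\times}$ be a locally $L$-analytic character, of derivative $\lambda\in \ft^*$. For a polynomial $\phi\in E[N^-]$, define
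\begin{equation*}
f_{\kappa,\phi}: \Omega(\cO_L)\ra E, \qquad y\mapsto \phi(\nu(y))\,\kappa(t(y)).
\end{equation*}
Under right translation, this function is a highest weight vector of weight $\lambda$. So $Z(\fg)$ acts on it via $\chi_{\lambda}$. Differentiating on the left, we obtain an anti-homomorphism $r_{\lambda}$ from $U(\fg)$ to the Weyl algebra of $N^-$, characterized by
\begin{equation*}
\frac{d}{ds} f_{\kappa,\phi}(\exp(sY)y)\Big|_{s=0}=f_{\kappa,r_{\lambda}(Y)\phi}(y), \qquad Y\in \fg.
\end{equation*}
As the elements of $Z(\fg)$ are bi-invariant operators, we have $r_{\lambda}(z)=\chi_{\lambda}(z)$ for $z\in Z(\fg)$. Explicitly, for $n\in N^-$ write $\Ad_n^{-1}Y=Y_-(n)+Y_0(n)+Y_+(n)$ along $\fn^-\oplus \ft\oplus \fn^+$. Then $r_{\lambda}(Y)$ is the sum of the vector field $n\mapsto nY_-(n)$ and the function $\lambda(Y_0(n))$.

Let $y_1,\dots,y_d$ be the coordinates on $N^-$, and $\cD_m:=\cO[y_i,\, p^m\partial/\partial y_i]$. Let $\widehat{\cD}_m$ be obtained by completing $\cD_m$ and inverting $p$. This algebra acts on the Tate algebra $E\langle y_1,\dots,y_d\rangle$. An element $\sum_{\beta} a_{\beta}(y)(p^m\partial)^{\beta}$ which annihilates all polynomials is zero, as one sees by applying it to $y^{\beta}$ and using induction on $|\beta|$.

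\begin{lemma}[cf. \cite{AW14}]\label{duflo}
Suppose $p^m\lambda(\ft_{\cO})\subset \varpi\cO$. Then $r_{\lambda}$ extends to a continuous map $\widehat{U}_m\ra \widehat{\cD}_m$, whose kernel is $I_m(\chi_{\lambda})$.
\end{lemma}
\begin{proof}
By the explicit formula, $r_{\lambda}(U_m)\subset \cD_m$. Modulo $\varpi$, the terms $p^m\lambda(Y_0(n))$ vanish. So the map $U_m/\varpi\ra \cD_m/\varpi$ is the pull-back of functions along
\begin{equation*}
T^*N^-_{\F}\cong N^-_{\F}\times \fn^+_{\F}\ra \fg_{\F}, \qquad (n,\eta)\mapsto \Ad_n\eta.
\end{equation*}
The image of this morphism is dense in $\cN$, and $\cN$ is reduced. Hence the $r_{\lambda}(Y_m^{\alpha})$, $\alpha\in A$, are linearly independent modulo $\varpi$, that is, they form an orthonormal family. Since $r_{\lambda}(v)=\sum_{\alpha}\chi_{\lambda}(c_{\alpha}(v))\,r_{\lambda}(Y_m^{\alpha})$, we conclude by Lemma \ref{kostant}.
\end{proof}

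For a type $\sigma$, put $b(\kappa,\sigma):=(\chi_{\lambda},\kappa|_Z\,\omega_{\sigma})\in \cB$. Let $\cP(\kappa,\sigma)\subset \cC$ be the span of the functions
\begin{equation}\label{coef}
h\mapsto s(h)f_{\kappa,\phi}(h\xi),
\end{equation}
where $s$ is a matrix coefficient of $\sigma$, $\phi\in E[N^-]$ and $\xi\in \Xi$. Right translation by $\xi$ commutes with $Z(\fg)$, so $\cP(\kappa,\sigma)\subset \cC[b(\kappa,\sigma)]$. Since $\nu$ and $t$ are morphisms defined over $\Z$, we also have $\cP(\kappa,\sigma)\subset \cC_m$ as soon as $\sigma$ is trivial on $K_m$ and $\kappa$ is analytic on $T^{\rig}\cap \bG_m$.

\begin{proposition}\label{ps}
The space $\cP(\kappa,\sigma)$ is dense in $\cC[b(\kappa,\sigma)]$.
\end{proposition}
\begin{proof}
Let $u\in \cC^*$ annihilate $\cP(\kappa,\sigma)$, and put $\omega:=\kappa|_Z\,\omega_{\sigma}$. Let $m$ be so large that $\sigma$ is trivial on $K_m$, $\cP(\kappa,\sigma)\subset \cC_m$, and Lemma \ref{duflo} applies. Put $K'=K_{m+2}$ and let $g\in K$. By Proposition \ref{closed} (1), it suffices to show $v:=v_{m,g}(\omega)\in I_m(\chi_{\lambda})$.

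Choose a matrix coefficient $s$ of $\sigma$ with $s(g)=1$. Let $\phi\in E[N^-]$, $\xi\in \Xi$, and let $f$ be the function (\ref{coef}). We first show
\begin{equation}\label{cut}
u(1_{gK'Z}\,f)=0.
\end{equation}
By Lemma \ref{flag} (2), the images of $gK'Z$ and of its complement under $h\mapsto \nu(h\xi)$ are disjoint compact subsets of $\cO^d$. So there is a function $\psi$ on $\cO^d$, constant modulo $p^j$ for some $j\geq 2$, such that $1_{gK'Z}(h)=\psi(\nu(h\xi))$. View $\psi$ as an element of $\cO(\bD_j^d)$. By Lemma \ref{runge}, there are polynomials $\phi_i$ converging to $\psi\phi$ in $\cO(\bD_j^d)$. The map $h\mapsto \nu(h\xi)$ sends $K\bG_j$ into $\bD_j^d$. Hence the functions $\phi_i(\nu(h\xi))$ converge to $1_{gK'Z}(h)\phi(\nu(h\xi))$ in $\cC_j$. Multiplying by the fixed function $s(h)\kappa(t(h\xi))$, we see that $1_{gK'Z}f$ lies in the closure of $\cP(\kappa,\sigma)$. This gives (\ref{cut}).

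By (\ref{local}) and (\ref{cut}), $\langle v,f\rangle_g=0$. On the other hand, $s$ is equal to $1$ near $g$, and $g\exp(Y)\xi=\exp(\Ad_gY)g\xi$. So
\begin{equation*}
\langle D,f\rangle_g=\kappa(t(g\xi))\cdot \big(r_{\lambda}(\Ad_gD)\phi\big)(\nu(g\xi))
\end{equation*}
for $D\in U(\fg)$, and by continuity for $D\in \widehat{U}_m$. Now let $\xi$ vary. The element $r_{\lambda}(\Ad_gv)\phi$ of the Tate algebra vanishes on $\nu(g\Xi)$, a non-empty open subset of $\cO_L^d$, hence it is zero. As $\phi$ is arbitrary, $r_{\lambda}(\Ad_gv)=0$. By Lemma \ref{duflo}, $\Ad_gv\in I_m(\chi_{\lambda})$. This ideal is stable under $\Ad_g^{-1}$, and the proposition follows.
\end{proof}

\begin{corollary}\label{radius}
For any $b\in \cB$, there exists $m$ such that $\cC_m\cap \cC[b]$ is dense in $\cC[b]$.
\end{corollary}
\begin{proof}
It suffices to write $b=(\chi,\omega)$ in the form $b(\kappa,\sigma)$. Enlarging $E$, choose $\lambda$ with $\chi_{\lambda}=\chi$, and extend the character $\exp(\lambda(\log t))$ from an open subgroup to a character $\kappa$ of $T(\cO_L)$. Then $\omega\kappa^{-1}|_Z$ is smooth. Extend it trivially to $ZK_j$ for $j$ large, and let $\sigma$ be the induced representation of $K$.
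\end{proof}

\subsection{Algebraic weights}
An integral weight $\lambda$ is viewed both as an element of $\ft^*$ and as a character of $T(\cO_L)$. For a set $\Sigma$ of dominant integral weights and $a\geq 0$, let $\Sigma_a$ be the set of $\lambda\in \Sigma$ such that $\lambda_i-\lambda_{i+1}\geq a$ for all $i<n$, in each factor of $G$. For a type $\sigma$, put
\begin{equation*}
\cZ(\Sigma,\sigma):=\bigcap_{a\geq 0}\overline{b(\Sigma_a,\sigma)}\subset \cB,
\end{equation*}
the bar denoting the Zariski closure. Thus $\Sigma$ is deep if $\cZ(\Sigma,\sigma)=\overline{b(\Sigma,\sigma)}$. This condition is independent of $\sigma$, as $(\chi,\omega)\mapsto (\chi,\omega\omega_{\sigma})$ is an automorphism of $\cB$.

\begin{example}
Let $\mu$ be a regular dominant weight. Then $b(\lambda+j!\mu,\sigma)$ tends to $b(\lambda,\sigma)$ as $j\ra \infty$. So any set $\Sigma$ with $\Sigma+\mu\subset \Sigma$ is deep. This includes $\{k\mu\}_{k\geq 0}$ and the set of all dominant weights. For the latter, $\cZ(\Sigma,\sigma)=\cB$.
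\end{example}

\begin{lemma}\label{trunc}
Let $\lambda\in \Sigma_a$, $\xi\in \Xi$, and let $\phi\in E[N^-]$ have degree at most $a$. Then $h\mapsto f_{\lambda,\phi}(h\xi)$ is a matrix coefficient of $V_{\lambda}$.
\end{lemma}
\begin{proof}
We may assume $\phi$ is a monomial and work in one factor of $G$. Let $\Delta_i$ be the leading principal minor of size $i$. We have $\lambda(t(y))=\Delta_n(y)^{\lambda_n}\prod_{i<n}\Delta_i(y)^{\lambda_i-\lambda_{i+1}}$. Each coordinate of $\nu(y)$ is a minor of $y$ divided by some $\Delta_i(y)$ with $i<n$. So $f_{\lambda,\phi}$ extends to a regular function on $G$. Being a highest weight vector of weight $\lambda$, it generates a copy of $V_{\lambda}$ under right translation. The function in the statement belongs to this copy.
\end{proof}

\begin{theorem}\label{main}
Let $\Sigma$ be a set of dominant integral weights. There exists $c\geq 0$ with the following property. For any type $\sigma$, the closed span in $\cC$ of the matrix coefficients of the $\sigma\otimes V_{\lambda}$, $\lambda\in \Sigma$, contains $\cC[b]$ for all $b\in \overline{b(\Sigma_c,\sigma)}$. In particular, it contains $\cC[b]$ for all $b\in \cZ(\Sigma,\sigma)$.
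\end{theorem}
\begin{proof}
The character space of $T(\cO_L)$ is a finite union of open polydiscs. The algebraic characters take values in $\cO_L^{\times}$, so they all lie in one affinoid open $\cW$. The Zariski closures of the $\Sigma_a$ in $\cW$ form a decreasing sequence. As $\cO(\cW)$ is noetherian, there exists $c$ such that the sequence is constant for $a\geq c$.

Let $u\in \cC^*$ annihilate the matrix coefficients of $\sigma\otimes V_{\lambda}$ for all $\lambda\in \Sigma$. Fix $s$, $\phi$, $\xi$ as in (\ref{coef}). The universal character $T(\cO_L)\ra \cO(\cW)^{\times}$ is locally $\Q_p$-analytic (cf. \cite[\S~6.4]{Em17}). Hence
\begin{equation*}
\kappa\longmapsto u\big(h\mapsto s(h)\phi(\nu(h\xi))\kappa(t(h\xi))\big)
\end{equation*}
is an element of $\cO(\cW)$. By Lemma \ref{trunc}, it vanishes on $\Sigma_a$ for $a=\max(c,\deg \phi)$. By the choice of $c$, it then vanishes on $\Sigma_c$.

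Since $s$, $\phi$, $\xi$ are arbitrary, $u$ annihilates $\cP(\lambda,\sigma)$ for all $\lambda\in \Sigma_c$. By Proposition \ref{ps}, $b(\Sigma_c,\sigma)\subset \cB_u$. By Proposition \ref{closed} (2), $\cB_u$ contains $\overline{b(\Sigma_c,\sigma)}$. We conclude by the Hahn--Banach theorem.
\end{proof}

\section{$p$-adic automorphic forms}
We apply the above results to Hecke algebras, first in an abstract setting.

\subsection{Hecke actions on locally analytic vectors}\label{secax}
Let $M$ be a finitely generated projective $\cO[[K]]$-module, and $\Pi:=\Hom_{\cO}^{\mathrm{cont}}(M,E)$. Let $R$ be a complete local noetherian $\cO$-algebra with finite residue field and maximal ideal $\fm$, equipped with an $\cO$-algebra map $R\ra \End_{\cO[[K]]}(M)$.

Let $X:=(\Spf R)^{\rig}$. It is the increasing union of the affinoids $X_{(r)}$, where $\cO(X_{(r)})$ is obtained by completing $R[\fm^r/\varpi]$ and inverting $p$. As $X$ is a Stein space, its Zariski closed subsets are cut out by global functions. We refer to \cite{Con99} for irreducible components; recall that an affinoid meets only finitely many of them. We define $X^{\aut}$ and $X(\Sigma,\sigma)$ as in the introduction, and we assume:
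\begin{enumerate}
\item[(H1)] For any type $\sigma$ and any dominant $\lambda$, the ring $R[1/p]$ acts semisimply on the finite dimensional space $\Hom_K(\sigma\otimes V_{\lambda},\Pi)$.
\item[(H2)] There is a morphism $\zeta: X\ra \cB$ which takes the value $b(\lambda,1)$ on $X(\{\lambda\},1)$, for any dominant $\lambda$.
\end{enumerate}

Write $M$ as a direct summand of $\cO[[K]]^q$. Then $\Pi$ is a direct summand of the $q$-th power of the space of continuous functions on $K$. The projector $\pi$ and the elements of $R$ act by matrices over $\cO[[K]]$, through left translation. These matrices preserve $\cC_m^q$. The space of locally analytic vectors is $\Pi^{\an}=\pi(\cC^q)=\varinjlim_m \Pi_m$, where $\Pi_m:=\pi(\cC_m^q)$. The following lemma is known in the cases of interest, by Pan \cite{Pan20} and Dospinescu--Pa\v{s}k\=unas--Schraen \cite{DPS20}. We include the proof.

\begin{lemma}\label{action}
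(1) For each $m$, the action of $R$ on $\Pi_m$ extends continuously to $\cO(X_{(r)})$ for some $r$. In particular, $\cO(X)$ acts on $\Pi^{\an}$ by continuous operators.

(2) The algebra $Z(\fg)$ and the group $Z$ act on $\Pi^{\an}$ through $\zeta^*:\cO(\cB)\ra \cO(X)$.
\end{lemma}
\begin{proof}
(1) Let $J\subset \cO[[K]]$ be the two-sided ideal generated by $\varpi$ and the $h-1$, $h\in K_{m+1}$. The ring $\cO[[K]]$ acts on $\cC_m$ with norm at most $1$, and $J$ acts with norm at most $|\varpi|$. As $M/JM$ is finite, $\fm^rM\subset JM$ for some $r$. So the elements of $\fm^r$ act by matrices with entries in $J$. Thus $R[\fm^r/\varpi]$ acts on $\Pi_m$ with norm at most $1$, and the action extends to the completion.

(2) Let $z$ be an element of $Z(\fg)$ or of $Z$, viewed also as a function on $\cB$. By (H1) and (H2), the continuous operator $z-\zeta^*(z)$ annihilates the $V_{\lambda}$-isotypic part of $\Pi^{\an}$ for each $\lambda$. These parts span a dense subspace by Lemma \ref{runge}.
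\end{proof}

For $x\in X^{\aut}$, the eigenspace $\Pi[x]$ is a non-zero admissible Banach representation of $K$. So $\Pi[x]^{\an}\neq 0$, by the density of locally analytic vectors \cite[Thm.~7.1]{ST03}. Since $R[1/p]$ is dense in each $\cO(X_{(r)})$, the ring $\cO(X)$ acts on this space by evaluation at $x$. By Lemma \ref{action} (2), we have
\begin{equation}\label{eig}
0\neq \Pi[x]^{\an}\subset \Pi^{\an}[\zeta(x)].
\end{equation}

\subsection{Closures of classical points}

\begin{theorem}\label{dense}
Assume (H1) and (H2). Let $\sigma$ be a type and $\Sigma$ be a set of dominant weights.

(1) We have
\begin{equation*}
X^{\aut}\cap \zeta^{-1}(\cZ(\Sigma,\sigma))\ \subset\ \overline{X(\Sigma,\sigma)}\ \subset\ \zeta^{-1}\big(\overline{b(\Sigma,\sigma)}\big).
\end{equation*}
In particular, if $\Sigma$ is deep and $X^{\aut}=X$, then $\overline{X(\Sigma,\sigma)}=\zeta^{-1}(\cZ(\Sigma,\sigma))$.

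(2) The space $\overline{X(\Sigma,\sigma)}$ has finitely many irreducible components.

(3) For any $b\in \cB$, the set $X^{\aut}\cap \zeta^{-1}(b)$ is contained in the union of finitely many irreducible components of $\zeta^{-1}(b)$.
\end{theorem}
\begin{proof}
(1) By (\ref{eig}), $\zeta$ sends $X(\Sigma,\sigma)$ into $b(\Sigma,\sigma)$, which gives the second inclusion. For the first, let $f\in \cO(X)$ vanish on $X(\Sigma,\sigma)$. By (H1), $f$ annihilates the image of every $K$-equivariant map $\sigma\otimes V_{\lambda}\ra \Pi$ with $\lambda\in \Sigma$. Let $\cC'\subset \cC$ be the span of the matrix coefficients of these $\sigma\otimes V_{\lambda}$. As $\pi$ is $K$-equivariant, the continuous map $f\circ \pi$ vanishes on $(\cC')^q$, hence on its closure. By Theorem \ref{main}, $f$ annihilates $\pi(\cC[b]^q)=\Pi^{\an}[b]$ for all $b\in \cZ(\Sigma,\sigma)$. If $x\in X^{\aut}$ and $\zeta(x)\in \cZ(\Sigma,\sigma)$, we deduce from (\ref{eig}) that $f(x)=0$.

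(2) Choose $m$ such that $\sigma$ is trivial on $K_m$. For every $\lambda$, the matrix coefficients of $\sigma\otimes V_{\lambda}$ lie in $\cC_m$. So each point of $X(\Sigma,\sigma)$ has an eigenvector in $\Pi_m$. By Lemma \ref{action} (1), $X(\Sigma,\sigma)\subset X_{(r)}$ for some $r$. Each irreducible component of $\overline{X(\Sigma,\sigma)}$ meets $X(\Sigma,\sigma)$, hence meets the affinoid $X_{(r)}$. So there are finitely many.

(3) By Corollary \ref{radius}, $\Pi_m[b]$ is dense in $\Pi^{\an}[b]$ for some $m$. Let $r$ be as in Lemma \ref{action} (1). Let $Y$ be the union of the finitely many irreducible components of $\zeta^{-1}(b)$ that meet $X_{(r)}$, and let $f\in \cO(X)$ vanish on $Y$. By the Nullstellensatz, a power $f^j$ lies in the ideal of $\cO(X_{(r)})$ defining the fibre over $b$. By Lemma \ref{action} (2), $f^j$ annihilates $\Pi_m[b]$, hence $\Pi^{\an}[b]$. By (\ref{eig}), $f$ vanishes on $X^{\aut}\cap \zeta^{-1}(b)$. So this set is contained in $Y$.
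\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The setting is the following. We take a unitary group over a totally real field, compact at infinity, attached to a CM extension in which the places above $p$ split, and isomorphic to $\GL_n$ at these places. We fix a sufficiently small tame level, and a maximal ideal of the spherical Hecke algebra whose residual Galois representation is absolutely irreducible. Then $\Pi$ and $R$ are the corresponding components of the space of continuous automorphic forms and of the Hecke algebra.

The group $K$ acts freely on the adelic double coset space, with finitely many orbits. So $M$ is finitely generated and projective. The spaces in (H1) are spaces of classical automorphic forms, on which the spherical Hecke operators act semisimply. The ring $R$ carries a Galois representation $\rho$, whose Hodge--Tate weights at a classical point determine $\lambda$ by the usual shift (cf. \cite[\S~3]{CHT08}). The Sen polynomials of $\rho$ vary analytically \cite{Sen88}, and define the first coordinate of $\zeta$ (cf. \cite{DPS20}). The second coordinate is obtained from $\det \rho$ by class field theory. This gives (H2), and we apply Theorem \ref{dense} (1) and (2).
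\end{proof}

\subsection{The Sen-null hypersurface}\label{secmod}
We keep the setting and the hypothesis of Theorem \ref{thmA}. Let $K=\GL_2(\Z_p)$, $R=\bT$, and let $\Pi$ be the component at $\rhobar$ of the completed $H^1$ of the modular curves of tame level $\Gamma_1(N)$. We use the following results of Emerton.
\begin{itemize}
\item The dual $M$ of the unit ball of $\Pi$ is finitely generated and projective over $\cO[[K]]$. For a finite dimensional locally algebraic representation $W$ of $K$, the space $\Hom_K(W,\Pi)$ is the component at $\rhobar$ of the $H^1$ of the modular curve of level $N$ with coefficients in $W^{\vee}$. See \cite[\S~5.3]{Em11} and \cite[\S~4]{Em06}. (As $p\geq 5$, the finite subgroups of $\GL_2(\Q)$ have order prime to $p$, so no condition on $N$ is needed.)
\item We have $X^{\aut}=X$. This is a consequence of local-global compatibility \cite[Thm.~6.2.13]{Em11}, see also \cite[\S~6.3]{Pan22}. It is the only place where the hypothesis on $\rhobar|_{\Gal_{\Q_p}}$ is used.
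\end{itemize}
By the Eichler--Shimura isomorphism, (H1) holds, and for $\lambda_k:=(0,2-k)$ the set $X(\{\lambda_k\},1)$ consists of the eigenforms of level $N$ and weight $k$ that lift $\rhobar$. We normalize $\rho$ so that these have Hodge--Tate weights $0$ and $k-1$. A classical point of weight $(\mu_1,\mu_2)$ then has Hodge--Tate weights $-\mu_1$ and $1-\mu_2$. So (H2) holds with $\zeta(x)=(\chi_{\mu},\omega_x)$, where $-\mu_1$ and $1-\mu_2$ are the Sen weights of $\rho_x$, and $\omega_x$ is the character of $Z=\Z_p^{\times}$ corresponding to $\varepsilon(\det \rho_x)^{-1}|_{I_p}$.

\begin{proof}[Proof of Theorem \ref{thmA} and Corollary \ref{corA}]
Let $\cW_0$ be the component of $\widehat{Z}$ containing $z\mapsto z^{2-k_0}$. It is an open disc, and it contains $\omega_x$ for all $x\in X$. Let
\begin{equation*}
\cZ_0:=\{(\chi_{(0,\wt \omega)},\omega)\ |\ \omega\in \cW_0\}\subset \cB,
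\end{equation*}
where $\wt\omega$ is the derivative of $\omega$ at $1$. This is a closed subspace isomorphic to $\cW_0$, and $X_0=\zeta^{-1}(\cZ_0)$.

(1) Identify $k\in \Sigma$ with $\lambda_k$. For each $a$, the set $b(\Sigma_a,1)$ is an infinite subset of a closed disc in $\cZ_0$, hence is Zariski dense in $\cZ_0$. So $\Sigma$ is deep, $\cZ(\Sigma,1)=\cZ_0$, and Theorem \ref{dense} (1) applies.

If a component of $X_0$ contained no eigenform of level $N$ and weight $k$ for infinitely many $k\equiv k_0$, then (1) would fail for the set of these $k$. This proves Corollary \ref{corA}.

(2) The finiteness follows from (1) and Theorem \ref{dense} (2). For the bound, we extend scalars to $\bC_p$, which preserves the finiteness (cf. \cite[\S~3]{Con99}). Let $\cW^{\circ}$ be the disc of characters of $1+p\Z_p$. It acts on $X$ by twisting. As $p$ is odd, twisting gives an isomorphism $X\cong X^1\times \cW^{\circ}$, where $X^1$ is a fibre of $\det \rho|_{I_p}$. Let
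\begin{equation*}
Y:=\{(x,w)\in X^1\times \bA^1\ |\ -w \text{ is a Sen weight of } \rho_x\}.
\end{equation*}
Then $Y$ is finite and flat of degree $2$ over $X^1$, so it has at most twice as many components as $X$. Moreover $X_0\cong Y\times_{\bA^1,\wt}\cW^{\circ}$. The map $X_0\ra Y$ is surjective, and its fibres are the orbits of the group $\mu_{p^{\infty}}$ of characters of finite order.

The group $\mu_{p^{\infty}}$ is divisible, so it acts trivially on the finite set of irreducible components of $X_0$. Each component $C$ is therefore the preimage of its image $C'\subset Y$. This image is Zariski closed. Indeed, $\wt$ restricts to a finite map from each closed subdisc of $\cW^{\circ}$ centred at $1$ onto a disc in $\bA^1$, and these discs exhaust $\bA^1$. Above such a disc, $C'$ is the image of a closed subset under a finite map. The sets $C'$ cover $Y$, they are irreducible, and there are no inclusions among them. So they are the irreducible components of $Y$, and $X_0$ has as many components as $Y$.

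(3) The loci in question are the fibres of $\zeta$. As $X^{\aut}=X$, this is Theorem \ref{dense} (3).
\end{proof}

\subsection{Some complements}

\begin{remark}
The proof of Theorem \ref{thmA} (1) works for any type $\sigma$. Let $\Sigma$ be an infinite set of $k\geq 2$ such that $z^{2-k}\omega_{\sigma}\in \cW_0$. Then $X(\Sigma,\sigma)$ is Zariski dense in $X_0$. Taking for $\sigma$ a supercuspidal type, we see that the eigencurve lies in the closure of a set of classical forms of infinite slope and bounded level.
\end{remark}

\begin{remark}
We indicate what is not proved here.

(1) Some condition on $\Sigma$ is needed in Theorem \ref{thmB}. If $\Sigma$ is a single weight, $X(\Sigma,\sigma)$ is finite, while the corresponding fibre of $\zeta$ contains the classical points of that weight and of every type with the same central character. When $\Sigma$ stays within a bounded distance of a wall, $\cZ(\Sigma,\sigma)$ is empty, and Theorem \ref{dense} (1) gives only an upper bound.

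(2) For unitary groups we do not prove that $X^{\aut}=X$. When this holds, for instance when $M$ is flat over $R$, Theorem \ref{dense} identifies the closure of $X(\Sigma,\sigma)$ with all of $\zeta^{-1}(\cZ)$ for deep $\Sigma$, and shows that every fibre of $\zeta$ has finitely many irreducible components.

(3) If $X$ is a ball, the proof of Theorem \ref{thmA} (2) shows that $X_0$ is geometrically irreducible unless the discriminant of the Sen polynomial is a square on $X^1$. We have not excluded this possibility.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AW14} K.~Ardakov and S.~Wadsley, \emph{Verma modules for Iwasawa algebras are faithful}, M\"unster J. Math. 7 (2014).

\bibitem{Boc01} G.~B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).

\bibitem{Che11} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

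\bibitem{CHT08} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem{CS04} R.~Coleman and W.~Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, in: Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem{Con99} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem{DPS20} G.~Dospinescu, V.~Pa\v{s}k\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families of automorphic forms}, arXiv:2012.01041.

\bibitem{Em06} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem{Em11} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.

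\bibitem{Em17} M.~Emerton, \emph{Locally analytic vectors in representations of locally $p$-adic analytic groups}, Mem. Amer. Math. Soc. 248 (2017).

\bibitem{EP20} M.~Emerton and V.~Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem{GM98} F.~Gouv\^ea and B.~Mazur, \emph{On the density of modular representations}, in: Computational perspectives on number theory, AMS/IP Stud. Adv. Math. 7, 1998.

\bibitem{HMS22} E.~Hellmann, C.~Margerin and B.~Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, Duke Math. J. 171 (2022).

\bibitem{Jan04} J.~C.~Jantzen, \emph{Nilpotent orbits in representation theory}, in: Lie theory, Progr. Math. 228, Birkh\"auser, 2004.

\bibitem{Maz97} B.~Mazur, \emph{An ``infinite fern'' in the universal deformation space of Galois representations}, Collect. Math. 48 (1997).

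\bibitem{Pan20} L.~Pan, \emph{A note on some $p$-adic analytic Hecke actions}, arXiv:2012.11845.

\bibitem{Pan22} L.~Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem{ST03} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem{Sen88} S.~Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988).

\end{thebibliography}

\end{document}
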